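\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\good}{\mathrm{good}}
\newcommand{\rare}{\mathrm{rare}}
\newcommand{\low}{\mathrm{low}}
\DeclareMathOperator{\tr}{tr}

\title{The Minimal Size of a Convex Test of Random Utility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random utility on $n$ alternatives can be tested with $n2^{n-1}$ linear inequalities by extending the data to every menu. We prove that the base $2$ in this count is optimal. It remains optimal when only binary menus are observed, semidefinite constraints are allowed, and the test may overlook small violations. For every $\eps>0$ there are a tolerance $\delta>0$, independent of $n$, and a design with $O(n)$ binary menus on which every linear or semidefinite test with tolerance $\delta$ has size at least $2^{(1-\eps)n}$. In particular, the linear and semidefinite extension complexities of the linear ordering polytope are both $2^{n-o(n)}$. The results use no complexity-theoretic assumption.
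\end{abstract}

\section{Introduction}

To test random utility is to ask whether a vector of choice frequencies lies in a certain polytope. \cite{KS} describe this polytope with one variable for each of the $n!$ preferences over $n$ alternatives. \cite{Tur} extends the data to all menus and imposes the conditions of \cite{Fal} on the extension, which lowers the count to $n2^{n-1}$. This number now limits what can be done in practice. The implementations of \cite{CSZ} are constrained by memory to between 24 and 35 alternatives.

The count also looks wasteful. An experiment on binary choice produces fewer than $n^2$ numbers, yet the test fills in choice probabilities on about $2^n$ menus that nobody faced. An analyst might try to do better in four ways. She could choose other slack variables, run a simpler experiment, replace linear constraints by semidefinite ones, or accept a small error, since her data contain sampling error anyway.

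We show that the base $2$ survives all four changes at once. Given $\eps>0$, we construct a design with a linear number of binary menus on which every linear or semidefinite test of size below $2^{(1-\eps)n}$ accepts data at a fixed positive distance from the model. The same conclusion holds for almost every collection of binary menus and for menus of any fixed size. The small tolerance is necessary, since each fixed tolerance permits some exponential saving.

The exact case is already new. Characterizing the binary choice probabilities induced by random utility is a problem that goes back to \cite{Mar}. The best explicit lower bound that we know of on the size of a linear characterization is about $1.22^n$ \citep{Mak,KW}. We raise it to $2^{n-o(n)}$. Up to a subexponential factor, describing random utility on pairs is therefore as costly as describing it on all menus.

Section \ref{setup} defines tests and reviews the existing ones. Section \ref{results} states our results, and Section \ref{method} explains how they are obtained. Section \ref{discussion} discusses their scope and the related literature. Proofs are in the appendices.

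\section{Random Utility and Testing}\label{setup}

\subsection{Model}

Let $X$ be a set of $n$ alternatives. A \emph{domain} $\mathcal X$ is a collection of nonempty subsets of $X$, called menus. A \emph{random choice rule} $p$ specifies a probability distribution $p(\cdot,A)$ on each $A\in\mathcal X$. On binary menus we write $p_{a,b}$ for $p(a,\{a,b\})$.

\begin{dfn}
A random choice rule $p$ is \textbf{rationalizable} if some distribution $\nu$ over linear orders of $X$ satisfies $p(a,A)=\nu(a\text{ is best in }A)$ whenever $a\in A\in\mathcal X$.
\end{dfn}

When $\mathcal X$ consists of all binary menus, the rationalizable rules form the \emph{linear ordering polytope}. We use the word test for the system of constraints that a statistical procedure takes as its null hypothesis.

\begin{dfn}
A \textbf{test} of \textbf{size} $r$ is a set
\begin{equation}\label{test}
\mathcal T=\{p:\ \text{there is }y\text{ with }(p,y)\in\mathcal A\text{ and }S(p,y)\succeq0\}
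\end{equation}
that contains every rationalizable rule. Here $y$ is a vector of slack variables, $\mathcal A$ is an affine subspace, and $S$ is an affine map into the symmetric $r\times r$ matrices. The test is \textbf{linear} if $S$ is diagonal. It has \textbf{tolerance} $\delta$ if each $p\in\mathcal T$ is within $\delta$, in every coordinate, of some rationalizable rule. It is \textbf{exact} if it has tolerance $0$.
\end{dfn}

The size of a linear test is its number of inequalities. Equalities and slack variables are free, so adding linear equations to a set of the form (\ref{test}), or projecting it, does not increase its size. The least sizes of an exact linear test and of an exact test are known as the linear and semidefinite \emph{extension complexities} of the polytope.

\subsection{Current Methodology}

The test of \cite{KS} is exact and linear, with size $n!$. The following test is also exact and linear, with size $n2^{n-1}$.

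\begin{thm}[\cite{Tur}]\label{upper}
On any domain, $p$ is rationalizable if and only if there are numbers $q(a,A)\ge0$, indexed by $a\in A\subseteq X$, such that $\sum_a q(a,X)=1$ and
\begin{align*}
\sum_{B\supseteq A}q(a,B)&=p(a,A) &&\text{for }a\in A\in\mathcal X,\\
\sum_{a\in A}q(a,A)&=\sum_{b\notin A}q(b,A\cup\{b\}) &&\text{for }\emptyset\ne A\subsetneq X.
\end{align*}
\end{thm}

For binary menus, this is the network flow formulation of \cite{DS}.

\section{Limits on Testing}\label{results}

Our main result says that Theorem \ref{upper} has the best possible exponential rate.

\begin{thm}\label{main}
For every $\eps>0$ there are $\delta>0$ and $C$ such that the following holds for all large $n$. There is a domain of at most $Cn$ binary menus such that every test with tolerance $\delta$, on this domain or any domain containing it, has size at least $2^{(1-\eps)n}$.
\end{thm}

It matters for econometrics that $\delta$ does not depend on $n$. By Hoeffding's inequality, $O(\delta^{-2}\log n)$ observations per menu estimate all choice probabilities on this domain to within $\delta/3$. The violations that a small test overlooks are thus visible in samples of logarithmic size.

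The next result shows that $\delta$ must tend to zero with $\eps$.

\begin{prop}\label{converse}
Suppose that every menu has at most $k$ elements. For every positive integer $K$, there is a linear test with tolerance $k/K$ and size at most $Kn2^{(1-1/K)n}+k|\mathcal X|$.
\end{prop}

Theorems \ref{upper} and \ref{main} and Proposition \ref{converse} together give the following.

\begin{cor}\label{lop}
On the domain of all binary menus, the least size of a test with tolerance $\delta_n$ is $2^{n-o(n)}$ if and only if $\delta_n\to0$. The same is true for linear tests. In particular, the linear and semidefinite extension complexities of the linear ordering polytope are $2^{n-o(n)}$.
\end{cor}

The difficulty is also present in other common designs.

\begin{prop}\label{designs}
Fix $\eps>0$ and $\lambda\in(0,1]$. There is $\delta>0$ such that every test with tolerance $\delta$ has size at least $2^{(1-\eps)n}$ in each of the following cases.
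\begin{enumerate}
\item The domain consists of all menus with exactly $k$ elements, where $2\le k=o(n)$, and $n$ is large.
\item Each binary menu is observed independently with probability $\lambda$. Here the conclusion holds with probability tending to one.
\end{enumerate}
\end{prop}

\section{Methodology}\label{method}

\subsection{Encoding Quadratic Functions}\label{encoding}

We first make each alternative carry one bit, in such a way that binary choices reveal products of bits. Let $\mathcal G$ be a graph on $\{1,\dots,N\}$. Give each vertex $i$ a color $c(i)\in\{1,\dots,K\}$, where $K\ge2$ and adjacent vertices have different colors. The alternatives are the vertices together with $2K+1$ \emph{benchmarks} $b_0,\dots,b_{2K}$.

For $x\in\{0,1\}^N$, rank the benchmarks as $b_0\succ\dots\succ b_{2K}$. Place a vertex $i$ of color $c$ between $b_{c-1}$ and $b_c$ if $x_i=1$, and between $b_{K+c-1}$ and $b_{K+c}$ if $x_i=0$. The \emph{benchmark domain} compares consecutive benchmarks, each vertex with these four benchmarks, and the two ends of each edge. The placement determines a rationalizable rule $p^x$ on this domain. It satisfies
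\begin{equation}\label{moments}
p^x_{i,b_{c(i)}}=x_i,\qquad p^x_{j,i}=x_j(1-x_i)\quad\text{for each edge with }c(i)<c(j).
\end{equation}
Quadratic functions on $\mathcal G$ are therefore affine functions of choice probabilities. If $\mathcal G$ has bounded degree, a bounded number of benchmarks is enough.

\begin{dfn}
A function $f(x)=f_0+\sum_if_ix_i+\sum_{ij\in\mathcal G}f_{ij}x_ix_j$ is \textbf{$C$-admissible} if it is nonnegative on $\{0,1\}^N$ and all $|f_i|$ with $i\ge1$ and all $|f_{ij}|$ are at most $C$.
\end{dfn}

A test with small tolerance implies the weakened inequality $f+N\ge0$ for every admissible $f$. By duality, it then yields a factorization of these functions through positive semidefinite matrices. The following theorem bounds the order of such matrices. It applies equally to any semidefinite relaxation of Boolean quadratic optimization on $\mathcal G$.

\begin{thm}\label{quad}
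For every $\eps>0$ there is an integer $C$ such that, for all large $N$, some graph $\mathcal G$ with $N$ vertices and maximum degree at most $C$ has the following property. If $Q_f$ and $B_x$ are positive semidefinite matrices of order $r$ with
\[
f(x)+N=\tr(Q_fB_x)
\]
for all $C$-admissible $f$ and all $x\in\{0,1\}^N$, then $r\ge2^{(1-\eps)N}$.
\end{thm}

\subsection{Bounding the Factorization}

We use functions of the form $\|Z(x)+s\|^2-M/10$. The map $Z$ is sparse and linear, and $Z(x)+s$ lies in a coset of a lattice in $\Z^M$ that stays far from the origin. The dimension $M$ is a small constant fraction of $N$.

The argument has two parts. Lemma \ref{weight} builds a signed weight on the coset that behaves like a distribution concentrated near the origin. It gives a negative value to our functions and a nonnegative value to $|h|^2$ whenever the frequencies of $h$ lie in few small clusters. Lemma \ref{decode} shows that, if $r$ is exponentially smaller than $2^N$, then for a suitable $Z$ the factorization yields, up to a negligible error, a sum of squares of this kind.

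The second part is where the base $2$ is obtained. We treat it as a decoding problem. A vector from an $r$-dimensional space of functions of $x$ is multiplied by an unknown character of $Z(x)$, and a measurement must return a short list of clusters containing that character. We divide the bits into blocks and let each block vote on a few candidates. The bound on $r$ forces an $\eps$ fraction of the blocks to vote correctly, and this is enough.

\section{Discussion}\label{discussion}

Extending the data to all menus gives an optimal description of random utility, up to a factor $2^{o(n)}$, on every domain covered by Corollary \ref{lop} or Proposition \ref{designs}. No change of slack variables can lower the base. This applies in particular to every linear system to which the inference method of \cite{FSST} might be applied.

Our results have two limits. First, they are asymptotic. The tolerance delivered by the proof is extremely small, and we make no claim for a particular value of $n$. Second, they concern a system of constraints that is fixed before the data are seen. They do not bound the running time of a procedure that adapts to the data, such as the column generation of \cite{SCD}. An exponential improvement at arbitrarily small tolerance must therefore come from methods outside (\ref{test}), from special domains, or from restrictions on preferences.

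\subsection{Related Literature}

One related literature studies descriptions of random utility. \cite{Fis} surveys the binary choice problem. \cite{Fio} interprets the conditions of \cite{Fal} as a network flow, and \cite{DS}, \cite{Tur}, and \cite{CSZ} use this structure for testing. The closest lower bound comes from \cite{Mak}, who finds the correlation polytope on $n/2$ bits as a face of the linear ordering polytope. \cite{DS} conclude that the linear extension complexity is $2^{\Theta(n)}$, and the bound of \cite{KW} makes this $1.5^{\lfloor n/2\rfloor}$. That embedding spends two alternatives per bit, so it cannot give more than $2^{n/2}$.

A second literature studies the size of convex formulations. The link with factorizations is due to \cite{Yan}, \cite{GPT}, and \cite{FMPTW}. \cite{LRS} prove superpolynomial semidefinite lower bounds for explicit polytopes, and we follow them in testing a factorization against a signed weight. \cite{OAI} proves an exponential bound for the matching polytope. \cite{KL} prove bounds of the form $\exp(\Omega(n/\log^2n))$ for approximating constraint satisfaction problems, and \cite{BI} gives exponential bounds for exact and approximate formulations. To our knowledge, these papers do not determine the base of the exponent.

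Several of our tools are borrowed. The positivity argument in Lemma \ref{weight} adapts that of \cite{Gri} and \cite{Sch}. \cite{FSP} use sums of squares with few frequencies to construct formulations, and \cite{BDP} introduce the rescaling of factorizations. Lemma \ref{decode} draws on sequential decoding of quantum channels \citep{GLM}, the pinching inequality \citep{Hay}, and list recovery with expanders \citep{GI}.

\appendix

\section{Preliminary Results}

\subsection{Factorization}

The following lemma is standard.

\begin{lem}\label{factor}
Let $\mathcal T$ have the form (\ref{test}) with size $r$, and let $p^x$ be points of $\mathcal T$. There are matrices $B_x\succeq0$ of order at most $r+1$ such that every affine function $\ell$ that is nonnegative on $\mathcal T$ satisfies $\ell(p^x)=\tr(Q_\ell B_x)$ for all $x$, for some $Q_\ell\succeq0$.
\end{lem}

\begin{proof}
Replace $\mathcal A$ by the affine hull of the feasible pairs $(p,y)$. The range of $S$ at a relative interior point of the feasible set contains its range at every feasible point, and hence at every point of $\mathcal A$. Restrict $S$ to this range. The system is now strictly feasible. Semidefinite duality gives $Q\succeq0$ and $\mu\ge0$ with $\ell(p)=\tr(QS(p,y))+\mu$ on $\mathcal A$. Choose feasible pairs $(p^x,y^x)$, and put $B_x=S(p^x,y^x)\oplus1$ and $Q_\ell=Q\oplus\mu$.
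\end{proof}

\subsection{A Signed Weight}

Write $\T=\mathbb R/\Z$, $\Z_P=\Z/P\Z$, and $\ee(t)=e^{2\pi it}$. For $t$ in $\T$ or $\Z_P$, let $|t|$ be the least absolute value of a representative. Distances and balls in powers of $\T$ refer to the maximum over coordinates.

By \cite{Gal}, there is $\alpha>0$ with the following property. For every large multiple $M$ of $6$, some binary linear code $\mathcal C$ of length $M$ and minimum distance greater than $2\alpha M$ is defined by $M/2$ parity checks, with six coordinates in each check and three checks on each coordinate.

Put $G=3M/2$. Let $\mathbf g_1,\dots,\mathbf g_G\in\Z^M$ be the indicator vectors of the checks together with the doubled unit vectors. They generate the lattice $\Lambda=\{y:y\bmod2\in\mathcal C^\perp\}$. We have $|\mathcal C^\perp|\le2^{M/2}$, and a Hamming ball of radius $M/10$ has at most $2^{0.47M}$ points. So some $y^0\in\{0,1\}^M$ is at Hamming distance at least $M/10$ from $\mathcal C^\perp$, and
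\begin{equation}\label{far}
\|y\|^2\ge M/10\quad\text{for all }y\in\Lambda+y^0.
\end{equation}

For even $P$, let $\Gamma$ be the image of $\Lambda+y^0$ in $\Z_P^M$, with the uniform distribution. A \emph{frequency} is an element $\omega$ of $\Omega=(P^{-1}\Z/\Z)^M$, and its character is $y\mapsto\ee(\omega\cdot y)$. On $\Gamma$, two characters are proportional if their frequencies differ by an element of the subgroup $\mathcal C/2$, and orthogonal otherwise. Put $\theta(\omega)=(\omega\cdot\mathbf g_l)_{l\le G}\in\T^G$. Given $\rho>0$, call a subset of $\T^G$ \emph{thin} if it is covered by at most $2^{\rho M}$ balls of radius $\rho$.

\begin{lem}\label{weight}
There is an absolute constant $\rho$, the reciprocal of an integer, with the following property. For every large even $P$, and every $M$ that is large in terms of $P$, there is $\Phi:\Gamma\to\mathbb R$ such that
\begin{enumerate}
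\item[(a)] $|\Phi|\le P^{2M}$ and $\E\Phi\ge1$;
\item[(b)] $\E[\Phi(y)\phi(y_i)]\le1/40$ for all $i$ and all $\phi$ with $0\le\phi(t)\le9|t|^2$;
\item[(c)] $\E[\Phi|h|^2]\ge0$ whenever $h$ is a linear combination of characters whose values $\theta(\omega)$ lie in a thin set.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\sigma=\sqrt\rho$ and assume $\sigma+\rho\le1/100$. We fix $\rho$ at the end.

\emph{Step 1: a distribution near zero.} Let $\varphi$ be the function $\max\{0,1/40-|t|\}$ on $P^{-1}\Z/\Z$, scaled so that $\sum_t\varphi(t)^2=1$. Define $\kappa$ by $\kappa(t-t')=\sum_s\varphi(t-s)\varphi(t'-s)$. It is the characteristic function of the distribution $\mu_0(a)=P^{-1}|\sum_t\varphi(t)\ee(ta)|^2$ on $\Z_P$. Since $|\ee(a/P)-1|\ge4|a|/P$,
\[
\frac{16}{P^2}\sum_a\mu_0(a)|a|^2\le2-2\kappa(1/P)=\sum_t\big(\varphi(t+1/P)-\varphi(t)\big)^2=O(P^{-2}).
\]
Let $\mu$ draw from $\mu_0$ with probability $\beta$ and equal zero otherwise. For a small absolute constant $\beta>0$, we have $\sum_a\mu(a)|a|^2\le1/800$.

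\emph{Step 2: imitating it on $\Gamma$.} Let $\mathcal N$ consist of the frequencies with at most $\alpha M$ coordinates of size at least $1/5$. Define $\mathcal N'\supseteq\mathcal N$ in the same way with $1/4$ in place of $1/5$. If two coordinates differ by $1/2$, one of them has size at least $1/4$. By the distance of the code, each coset of $\mathcal C/2$ therefore meets $\mathcal N'$ at most once. For $\mathcal I\subseteq\{1,\dots,M\}$, define the real function
\[
D_{\mathcal I}(y)=\sum_{\omega\in\mathcal N}\ee(-\omega\cdot y)\prod_{i\in\mathcal I}\kappa(\omega_i).
\]
Let $D$ be its mean when $\mathcal I$ contains each coordinate independently with probability $\beta$. By orthogonality,
\begin{equation}\label{match}
\E[D(y)\ee(\omega\cdot y)]=\E_{y\sim\mu^{\otimes M}}\,\ee(\omega\cdot y)\quad\text{for }\omega\in\mathcal N.
\end{equation}
Likewise, $|\E[D_{\mathcal I}(y)\ee(\omega\cdot y)]|\le1$ for all $\mathcal I$ and $\omega$.

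Let $n_a$ count the multiples of $1/P$ in $[-a,a]$. Let $\chi_1(a)$ be the average of $\ee(ta)$ over the $n_\sigma$ multiples $t\in[-\sigma,\sigma]$, and put $\chi(y)=\prod_i\chi_1(y_i)$. The function $\Psi=n_\sigma^M\chi^2$ is nonnegative and has mean one on $\Gamma$. Since $\chi_1(a)^2\ge1-4\pi^2\sigma^2|a|^2$, the number $\lambda=\sum_a\mu(a)\chi_1(a)^2$ is at least $1-\rho$.

\emph{Step 3: near positivity.} Let $h$ be as in (c). Suppose that $\theta(\omega)$ and $\theta(\omega')$ lie in one ball of radius $\rho$. The doubled unit vectors show that $\omega-\omega'$ is within $\rho$ of some $\xi\in\{0,1/2\}^M$. Each check vector $\mathbf g$ then has $|\xi\cdot\mathbf g|\le8\rho<1/2$, so $\xi\in\mathcal C/2$. Hence there is $\Theta\subseteq\Omega$ with $|\Theta|\le2^{\rho M}$ such that, on $\Gamma$, the function $\chi h$ is a combination of characters with frequencies within $\sigma+\rho$ of $\Theta$. There are at most $|\Theta|n_{\sigma+\rho}^M$ of these. After merging proportional characters, Cauchy--Schwarz gives
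\begin{equation}\label{crude}
\E[D_{\mathcal I}|\chi h|^2]\ge-|\Theta|\,n_{\sigma+\rho}^M\,\E|\chi h|^2\quad\text{for every }\mathcal I.
\end{equation}

Consider the elements $\xi$ of $(\Theta-\Theta+\mathcal C/2)\cap\mathcal N'$ for which $\{i:|\xi_i|\ge0.08\}$ has more than $\alpha M/2$ members. There are at most $|\Theta|^2$ of them. Call $\mathcal I$ \emph{separating} if it meets each of these sets of coordinates. This fails with probability at most $|\Theta|^2e^{-\alpha\beta M/2}$.

We claim that the left side of (\ref{crude}) is nonnegative for separating $\mathcal I$. Extend $\chi h$ by zero from $\Gamma$ to $\Z_P^M$, and let $a(\omega)$ be its Fourier coefficients. They vanish unless $\omega$ is within $\sigma+\rho$ of $\Theta+\mathcal C/2$. For $s\in(P^{-1}\Z/\Z)^{\mathcal I}$, put $a_s(\omega)=a(\omega)\prod_{i\in\mathcal I}\varphi(\omega_i-s_i)$. Then
\begin{equation}\label{classes}
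\E[D_{\mathcal I}|\chi h|^2]=|\mathcal C|\sum_s\ \sum_{\omega-\omega'\in\mathcal N}a_s(\omega)\overline{a_s(\omega')}.
\end{equation}
Take $\omega,\omega'$ in the support of $a_s$ with $\omega-\omega'\in\mathcal N$. Their difference is within $0.02$ of some $\xi\in\Theta-\Theta+\mathcal C/2$, and this $\xi$ lies in $\mathcal N'$. For $i\in\mathcal I$ we have $|\omega_i-\omega_i'|\le0.05$, so $|\xi_i|\le0.07$. As $\mathcal I$ is separating, at most $\alpha M/2$ coordinates of $\xi$ have size at least $0.08$. So at most $\alpha M/2$ coordinates of $\omega-\omega'$ have size at least $1/10$. The sum of two such differences lies in $\mathcal N$. Thus $\omega-\omega'\in\mathcal N$ is an equivalence relation on the support of $a_s$. The inner sum in (\ref{classes}) is a sum of squared absolute values, one for each class, which proves the claim.

\emph{Step 4: the weight.} Averaging over $\mathcal I$ gives $\lambda^{-M}\E[D\chi^2|h|^2]\ge-\eta\,\E[\Psi|h|^2]$, where
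\[
\eta=\Big(\lambda^{-1}\,2^{3\rho}\,e^{-\alpha\beta/2}\,n_{\sigma+\rho}/n_\sigma\Big)^M.
\]
For large $P$, we have $n_{\sigma+\rho}/n_\sigma\le1+2\sigma$. Fix $\rho$ so small that $(1-\rho)^{-1}2^{3\rho}(1+2\sigma)<e^{\alpha\beta/2}$. Then $\eta\to0$ as $M\to\infty$. Put $\Phi=\lambda^{-M}D\chi^2+\eta\Psi$. This satisfies (c). It satisfies $|\Phi|\le P^{2M}$ because $|D|$ and $\Psi$ are at most $P^M$.

Both $\chi^2$ and $\chi^2\phi(y_i)$ are combinations of characters with frequencies in $\mathcal N$. So (\ref{match}) gives $\E\Phi=1+\eta$ and
\[
\E[\Phi\,\phi(y_i)]\le\frac{9}{800\lambda}+9\eta P^2\le\frac1{40}
\]
for large $M$.
\end{proof}

\subsection{Decoding}

Fix $\rho$ as in Lemma \ref{weight}, and fix $\eps\in(0,1/10)$. Let $k$ be a large even integer, and put $q=2^k$ and $d=2\lceil\sqrt k\rceil$. For large $G$, there is a $d$-regular graph on $\{1,\dots,G\}$ whose nontrivial eigenvalues have absolute value at most $3\sqrt d$ \citep{Fri}. Let $\partial g$ be the neighborhood of $g$ in this graph. The expander mixing lemma states that, for all vertex sets $S$ and $S'$,
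\begin{equation}\label{mixing}
\sum_{g\in S}|\partial g\cap S'|\ge\frac{d|S||S'|}G-3\sqrt{d|S||S'|}.
\end{equation}

Given an integer $m_0$, put $m=Gm_0$ and $N=km$. Divide $x\in\{0,1\}^N$ into \emph{blocks} $x^1,\dots,x^m\in\{0,1\}^k$, and divide the blocks into $G$ \emph{groups} of $m_0$ blocks each. A block $j$ in group $g$ will receive a $d\times k$ matrix $H_j$, with rows indexed by $\partial g$ and entries in $\{0,\dots,k-1\}$. Extending vectors by zero, put
\[
z(x)=\sum_jH_jx^j\in\Z^G.
\]

Let $\mathcal H$ be the space of functions $v:\{0,1\}^N\to\mathbb C^r$, with $\|v\|^2=\sum_x\|v(x)\|^2$. For $\theta\in\T^G$, let $U_\theta$ be multiplication by $\ee(\theta\cdot z(x))$. Given matrices $B_x\succeq0$ of order $r$, define $J:\mathbb C^r\to\mathcal H$ by $(Ju)(x)=2^{-N/2}B_x^{1/2}u$. A \emph{measurement} is a finite family of operators $V_o$ on $\mathcal H$ with $\sum_oV_o^*V_o=I$. The indices $o$ are its \emph{outcomes}.

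\begin{lem}\label{decode}
For every large even $k$ there is $c_0>0$ such that the following holds for all large $m_0$ and $M$. Suppose that $r\le2^{(1-4\eps)N}$ and $\tr B_x\le r$ for all $x$. Then there are matrices $H_j$, a measurement $(V_o)$, and thin sets $F_o$ such that, for all $\theta\in\T^G$ and $u\in\mathbb C^r$,
\[
\sum_{o:\ \theta\notin F_o}\|V_oU_\theta Ju\|^2\le e^{-c_0m}\big(\|Ju\|^2+\|u\|^2\big).
\]
\end{lem}

\begin{proof}
Put $w=\lceil\log k\rceil$ and $w_0=\lceil9/\eps^2\rceil$. Terms $o(1)$ tend to zero as $k\to\infty$, uniformly in everything except $\eps$. For a Hermitian operator $Y$, write $\{Y>a\}$ for the projection on its eigenspaces with eigenvalues above $a$.

Regard an operator on $\mathcal H$ as a $q\times q$ array indexed by the values of $x^j$, and let $\Delta_j$ delete the off-diagonal entries. Put $\Delta_{>j}=\Delta_{j+1}\cdots\Delta_m$. These maps commute, preserve the semidefinite order, and fix $I$. We use the pinching inequality $Y\preceq q\Delta_j(Y)$ for $Y\succeq0$, which follows from Cauchy--Schwarz.

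\emph{Step 1: free tuples.} The \emph{grid} is $(k^{-4}\Z/\Z)^d$. Let $a$ be uniform on $\{0,\dots,k-1\}^d$. A tuple $\tau=(t_1,\dots,t_w)$ of grid points is \emph{free} if, for every $i$, the function
\[
b_{\tau,i}(a)=\E\big[\ee(t_i\cdot a)\ \big|\ \ee(t_1\cdot a),\dots,\ee(t_{i-1}\cdot a)\big]
\]
has $L^2$ norm at most $1/k$. The entries of a free tuple are distinct. We claim that a set of grid points containing no free tuple is covered by $L=3k^{4w+2}$ balls of radius $\rho/2$.

To see this, take a maximal subset $\Theta$ with pairwise distances at least $\rho/2$, and consider the Gram matrix of the functions $\ee(t\cdot a)$, $t\in\Theta$. Fix $t\in\Theta$. Cut each coordinate circle into $2/\rho$ half-open arcs of length $\rho/2$, one of them centered at the coordinate of $t$. Each product of arcs contains at most one point of $\Theta$. Since $|\E\,\ee(sa_1)|\le1/(2k|s|)$, the absolute sum of row $t$ is at most $(1+4/(k\rho^2))^d\le3$. So the Gram matrix has norm at most $3$.

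Conditioning on fewer than $w$ of these functions is an orthogonal projection of rank at most $k^{4w}$. The squared norms of the projections of all the functions therefore sum to at most $3k^{4w}$. If $|\Theta|>L$, one projection has norm at most $1/k$, and we can build a free tuple one entry at a time. This proves the claim.

Let $T$ be the number of free tuples. The claim applied to $\{0,1/2\}^d$ gives $T\ge1$. Also $T\le k^{4dw}=q^{o(1)}$.

\emph{Step 2: one block.} Fix a block $j$ and an orthogonal projection $\Pi$ with $\Delta_j(\Pi)\preceq q^{-\eps}I$. Let $H_j$ have independent uniform columns $a^1,\dots,a^k$. For $t\in\T^d$, let $U_{j,t}$ be multiplication by $\ee(t\cdot H_jx^j)$. Put $\beta_{\tau,i}=\prod_{l=1}^k(1+|b_{\tau,i}(a^l)|)$, which has mean at most $3$. Call $H_j$ \emph{regular} if $\beta_{\tau,i}\le q^{\eps/3}$ for all free $\tau$ and all $i$. This has probability at least $1-3wTq^{-\eps/3}\ge1/2$.

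Fix a free $\tau$, and let $\E_i$ denote expectation conditional on $t_1^\top H_j,\dots,t_{i-1}^\top H_j$ modulo $1$. The columns remain independent under this conditioning. So $\E_i[U_{j,t_i}\Pi U_{j,t_i}^*]$ is the entrywise product of the array $\Pi$ with a tensor product of $k$ matrices $\left(\begin{smallmatrix}1&\bar b\\b&1\end{smallmatrix}\right)$, where $b=b_{\tau,i}(a^l)$. This tensor product is at most $\beta_{\tau,i}I$. The Schur product theorem gives
\begin{equation}\label{schur}
\E_i[U_{j,t_i}\Pi U_{j,t_i}^*]\preceq\beta_{\tau,i}\,\Delta_j(\Pi)\preceq\beta_{\tau,i}\,q^{-\eps}I.
\end{equation}

We now check the entries of $\tau$ in turn. Start with $V_{\tau,\emptyset}=I$. For a string $s\in\{0,1\}^{i-1}$, put
\[
R_s=\big\{V_{\tau,s}U_{j,t_i}\Pi U_{j,t_i}^*V_{\tau,s}^*>q^{-\eps/3}\big\}
\]
if $\beta_{\tau,i}\le q^{\eps/3}$, and $R_s=0$ otherwise. Define $V_{\tau,s1}=R_sV_{\tau,s}$ and $V_{\tau,s0}=(I-R_s)V_{\tau,s}$. The operators $V_{\tau,s}$ with $s\in\{0,1\}^w$ form a measurement. Write $|s|$ for the number of ones in $s$. The outcome $(\tau,s)$ \emph{names} $t_i$ if $s_i=1$ and $|s|\le w_0$.

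For $s\in\{0,1\}^{i-1}$, the contraction $V_{\tau,s}$ and the number $\beta_{\tau,i}$ are fixed under $\E_i$. So (\ref{schur}) gives $\E_iR_s\preceq q^{-\eps/3}I$. By induction, $\E[V_{\tau,s}^*V_{\tau,s}]\preceq q^{-\eps|s|/3}I$. Let $Y$ be the sum of $V_{\tau,s}^*V_{\tau,s}$ over free $\tau$ and $s\in\{0,1\}^w$ with $|s|>w_0$. Define three orthogonal projections that sum to $I$:
\[
\Pi^{\rare}=\{\Pi\Delta_j(Y)\Pi>q^{-2}\},\qquad\Pi^{\good}=\Pi-\Pi^{\rare},\qquad\Pi^{\low}=I-\Pi.
\]
Then
\begin{equation}\label{rare}
\E\,\Pi^{\rare}\preceq q^2\,T\,2^wq^{-\eps w_0/3}I\preceq q^{-2/\eps}I.
\end{equation}

Suppose that $H_j$ is regular, and apply the measurement for $\tau$ to $U_{j,t_i}v$, where $v$ is a unit vector in the range of $\Pi^{\good}$. By the definition of $R_s$, the outcomes with $s_i=0$ have total squared norm at most $2^wq^{-\eps/3}$. Pinching gives $U_{j,t_i}^*YU_{j,t_i}\preceq q\Delta_j(Y)$, so those with $|s|>w_0$ have total squared norm at most $1/q$. Moreover, if $t$ is within $k^{-4}$ of $t_i$, then $\|U_{j,t}-U_{j,t_i}\|\le2\pi d/k^2=o(1)$.

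For such $t$ and an arbitrary $v\in\mathcal H$, apply the measurement to $U_{j,t}v$. The outcomes that do not name $t_i$ have total squared norm at most $(o(1)\|v\|+\|v-\Pi^{\good}v\|)^2$. Hence
\begin{equation}\label{vote}
\sum_{s:\ (\tau,s)\text{ names }t_i}\|V_{\tau,s}U_{j,t}v\|^2\ge\|\Pi^{\good}v\|^2-o(1)\|v\|^2.
\end{equation}

\emph{Step 3: all blocks.} We draw the $H_j$ independently and apply Step 2 for $j=1,\dots,m$, with projections $\Pi_j$ defined below. An \emph{elementary operator} of block $j$ is a product
\[
V_{j,\tau,s}\ \mathbf 1\{H_jx^j=z\}\ \Pi_j^{\mathrm{type}},
\]
where $s\in\{0,1\}^w$, $z\in\{0,\dots,k^2-1\}^d$, and the type is good, rare, or low. Counted by their labels, there are $W=3T2^wk^{2d}=q^{o(1)}$ of them. Let $\mathrm{wt}(S)$ be $q^{1-\eps}$ if $S$ is low and $1$ otherwise. Put $r_j=rq^{j-m}W^j$ and $\Sigma_0=JJ^*$, and define recursively
\[
\Pi_j=\{\Delta_{>j}(\Sigma_{j-1})>q^\eps r_{j-1}\},\qquad\Sigma_j=\sum_S\mathrm{wt}(S)\,S\Sigma_{j-1}S^*,
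\]
where $S$ runs over the elementary operators of block $j$. The projection $\Pi_j$ depends only on $H_1,\dots,H_{j-1}$. It commutes with multiplication by every function of $x^{j+1},\dots,x^m$, and so do all the operators built from it in Step 2.

We claim that $\Delta_{>j}(\Sigma_j)\preceq r_jI$. For $j=0$ this follows from $B_x\preceq rI$. Assume it for $j-1$. Then
\[
\Delta_j(\Pi_j)\preceq\frac{\Delta_{>j-1}(\Sigma_{j-1})}{q^\eps r_{j-1}}\preceq q^{-\eps}I,
\]
as Step 2 requires. By pinching, $\Delta_{>j}(\Sigma_{j-1})\preceq qr_{j-1}I$. On the range of $\Pi_j^{\low}$, this operator is at most $q^\eps r_{j-1}I$. Each of the $W$ terms $\mathrm{wt}(S)S\Delta_{>j}(\Sigma_{j-1})S^*$ of $\Delta_{>j}(\Sigma_j)$ is thus at most $qr_{j-1}I$, which proves the claim.

In particular, $\Sigma_m\preceq rW^mI$. Consider a sequence $S_1,\dots,S_m$ of elementary operators, one from each block. If at least $(1-2\eps)m$ are low, then
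\[
\|S_m\cdots S_1J\|^2\le rW^mq^{-(1-\eps)(1-2\eps)m}\le W^mq^{-\eps m},
\]
because $r\le q^{(1-4\eps)m}$. If at least $\eps m$ are rare, apply (\ref{rare}) conditionally, starting from the last block. In the Frobenius norm, this gives $\E\|S_m\cdots S_1J\|_F^2\le q^{-2m}\|J\|_F^2\le q^{-m}$, since $\|J\|_F^2\le r$. Sum over these sequences, and recall that all $H_j$ are regular with probability at least $2^{-m}$. We can therefore fix regular $H_1,\dots,H_m$ such that
\begin{equation}\label{fewgood}
\|S_m\cdots S_1J\|^2\le(2Wq^{-\eps})^m\quad\text{whenever fewer than $\eps m$ of the $S_j$ are good.}
\end{equation}

Our measurement has outcomes $o=((\tau_j,s_j))_{j\le m}$ and operators
\[
V_o=T^{-m/2}\,V_{m,\tau_m,s_m}\cdots V_{1,\tau_1,s_1}.
\]
We say that block $j$ \emph{uses} $\tau_j$.

\emph{Step 4: the lists.} Fix an outcome $o$. The \emph{list} of group $g$ consists of the grid points $t$ with the following property. For every free $\tau$ containing $t$, the number of blocks in the group that use $\tau$ and name $t$ is strictly greater than $w_0/w$ times the number that use $\tau$. A block names at most $w_0$ points, so a list contains no free tuple. By Step 1, it is covered by $L$ balls of radius $\rho/2$.

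For $\theta\in\T^G$, let $\theta_g$ be its restriction to $\partial g$ and let $[\theta_g]$ be a nearest grid point, with ties broken by a fixed rule. Define $F_o$ as the set of $\theta$ for which $[\theta_g]$ is on the list of $g$ for at least $\eps G/2$ groups.

We check that $F_o$ is thin. Choose an absolute constant $\gamma>0$ with $\rho^{-\gamma G}\le2^{\rho M/2}$. Take $\theta\in F_o$, and let $S$ be the corresponding set of groups. For $d\ge72/(\eps\gamma)$, (\ref{mixing}) shows that any set of at least $\gamma G$ coordinates has at least $\gamma d/2$ members in $\partial g$ for some $g\in S$. Choosing greedily, we find at most $2G/(\gamma d)$ groups in $S$ whose neighborhoods cover all but $\gamma G$ coordinates.

To locate $\theta$ within $\rho$, it is enough to specify these groups, one of $L$ balls for each, and one of $1/\rho$ arcs for each uncovered coordinate. Since $\log L=o(d)$, the number of possibilities is at most $2^{o(1)G}\rho^{-\gamma G}\le2^{\rho M}$.

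\emph{Step 5: the error.} Fix $\theta$ and $u$. If $\theta\notin F_o$, there are a set $\mathcal B$ of at least $(1-\eps/2)G$ groups and free tuples $\tau^g\ni[\theta_g]$, $g\in\mathcal B$, that witness the absence of $[\theta_g]$ from the list of $g$. There are at most $(T+1)^G$ such witnesses. Fix one.

For a block $j$ in a group $g\in\mathcal B$, put $\lambda_j(\tau^g,s)=2^{w_0/w-1}$ if $(\tau^g,s)$ names $[\theta_g]$, and $\lambda_j(\tau^g,s)=2^{w_0/w}$ if it does not. In all other cases put $\lambda_j(\tau,s)=1$. Every outcome with this witness has $\prod_j\lambda_j(\tau_j,s_j)\ge1$. For $\zeta\in\mathbb C$ and a block $j$ in group $g$, define
\[
A_{j,\tau,s}(\zeta)=\sqrt{\lambda_j(\tau,s)/T}\ V_{j,\tau,s}\,U_{j,\theta_g}\big(\Pi_j^{\good}+\zeta(I-\Pi_j^{\good})\big).
\]
Let $\psi(\zeta)=\sum_{l=0}^m\zeta^l\psi_l$ be the vector whose component at $o$ is $A_{m,\tau_m,s_m}(\zeta)\cdots A_{1,\tau_1,s_1}(\zeta)Ju$. The operator $U_\theta$ is the product of the $U_{j,\theta_g}$, and each of these commutes with the measurement operators of earlier blocks. Hence
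\[
\|\psi(1)\|^2=\sum_o\|V_oU_\theta Ju\|^2\prod_j\lambda_j(\tau_j,s_j).
\]
This bounds the contribution of the outcomes with our witness.

For a block in a group of $\mathcal B$, (\ref{vote}) and $w_0/w=o(1)$ give
\[
\sum_{\tau,s}\|A_{j,\tau,s}(1)v\|^2\le\Big(1+\frac\eta T\Big)\|v\|^2-\frac1{2T}\|\Pi_j^{\good}v\|^2,
\]
where we may take $\eta=\eps/40$ for large $k$. Let $a=1-1/(2T)$ and $|\zeta|^2=a$. Applying the inequality to $\Pi_j^{\good}v+\zeta(I-\Pi_j^{\good})v$ gives $\sum_{\tau,s}\|A_{j,\tau,s}(\zeta)v\|^2\le(a+\eta/T)\|v\|^2$. For other blocks, the sum is at most $\|v\|^2$. So $\|\psi(\zeta)\|^2\le(a+\eta/T)^{(1-\eps/2)m}\|Ju\|^2$ on this circle. By Cauchy's estimate, for $l\le(1-\eps)m$,
\[
\|\psi_l\|^2\le a^{\eps m/2}(1+2\eta/T)^m\|Ju\|^2\le e^{-\eps m/(5T)}\|Ju\|^2.
\]

For the remaining coefficients, expand $U_{j,\theta_g}=\sum_z\ee(\theta_g\cdot z)\mathbf 1\{H_jx^j=z\}$ and $I-\Pi_j^{\good}=\Pi_j^{\rare}+\Pi_j^{\low}$. This writes $\sum_{l>(1-\eps)m}\psi_l$ as a sum of at most $W^m$ vectors. Each has norm at most $2^{m/2}\|S_m\cdots S_1Ju\|$ for a sequence covered by (\ref{fewgood}). The squared norm of the sum is at most $(4W^3q^{-\eps})^m\|u\|^2\le e^{-m}\|u\|^2$.

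Summing over witnesses, the error in the lemma is at most
\[
2(T+1)^G\Big((m+1)^2e^{-\eps m/(5T)}\|Ju\|^2+e^{-m}\|u\|^2\Big).
\]
Since $G=m/m_0$, the lemma holds with $c_0=\eps/(6T)$ for large $m_0$.
\end{proof}

\section{Omitted Proofs}

\subsection{Proof of Theorem \ref{quad}}

Fix $\eps\in(0,1/10)$, and take $k$ and $c_0$ from Lemma \ref{decode}. Put $P=20dk^2m_0$. Fix $m_0$ so large that Lemmas \ref{weight} and \ref{decode} apply and
\begin{equation}\label{choice}
P^2e^{-3c_0m_0/4}\le1/2.
\end{equation}
Only $M$ now tends to infinity. We prove $r>2^{(1-4\eps)N}$ for $N=3km_0M/2$. Consecutive values of $N$ of this form differ by a constant, so the theorem follows by adding isolated vertices and rescaling $\eps$.

\emph{The functions.} For any choice of the $H_j$, put $Z(x)=\sum_lz_l(x)\mathbf g_l\in\Lambda$. We have $0\le z_l\le dk^2m_0$, so $0\le Z_i\le P/4$. Let $s$ range over the points of $\Lambda+y^0$ in $[-P/2,P/2)^M$, and define
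\[
f_s(x)=\frac{20N}M\Big(\|Z(x)+s\|^2-\frac M{10}\Big).
\]
These functions are nonnegative by (\ref{far}). Whatever the $H_j$, a bit can enter only a fixed set of at most $6d$ coordinates of $Z$, and a coordinate can involve only a fixed set of at most $4dkm_0$ bits. Let $\mathcal G$ join two bits if they can enter the same coordinate. For some $C$ depending only on $k$ and $m_0$, this graph has degree at most $C$ and every $f_s$ is $C$-admissible.

\emph{Rescaling.} Suppose that there is a factorization with $r\le2^{(1-4\eps)N}$. Restrict to the span of the ranges of the $B_x$, reducing $r$ if necessary. Choose a matrix of largest determinant in their convex hull, and change basis so that it is $I$. The first-order condition gives $\tr B_x\le r$. Apply Lemma \ref{decode} to choose the $H_j$. After dividing by $20N/M$, we have matrices $Q_s\succeq0$ with
\[
\tr(Q_sB_x)=\|Z(x)+s\|^2-M/20\le P^2M.
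\]
Since $I$ is an average of the $B_x$, also $\tr Q_s\le P^2M$. Take $\Phi$ from Lemma \ref{weight}. With $s$ and $x$ uniform, define
\[
\Xi=\E_s\E_x\big[\Phi(Z(x)+s)\tr(Q_sB_x)\big].
\]

\emph{Upper bound on $\Xi$.} Fix $x$. Then $y=Z(x)+s\bmod P$ is uniform on $\Gamma$. The integer $Z_i(x)+s_i$ is the representative of $y_i$ in $Z_i(x)+[-P/2,P/2)$. Its absolute value is $|y_i|$ if $|y_i|<P/4$, and is at most $3P/4\le3|y_i|$ otherwise. Parts (a) and (b) of Lemma \ref{weight} give
\[
\Xi\le M/40-M/20=-M/40.
\]

\emph{Lower bound on $\Xi$.} Fix $s$ and $u\in\mathbb C^r$. For $y\in\Gamma$, put
\begin{align*}
h_o(y)&=|\Gamma|^{1/2}\,V_o\,\mathbf 1\{Z(x)+s\equiv y\bmod P\}\,Ju\\
&=|\Gamma|^{-1/2}\sum_\omega\ee(\omega\cdot(s-y))\,V_oU_{\theta(\omega)}Ju,
\end{align*}
where $\omega$ runs over representatives of the $|\Gamma|$ cosets of $\mathcal C/2$. Since $(V_o)$ is a measurement, $\sum_o\E_y\|h_o(y)\|^2=\|Ju\|^2$ and
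\begin{equation}\label{squares}
\E_x\big[\Phi(Z(x)+s)\,u^*B_xu\big]=\sum_o\E_y\big[\Phi(y)\|h_o(y)\|^2\big].
\end{equation}

Let $h_o'$ retain the terms with $\theta(\omega)\in F_o$. The set $-F_o$ is thin, so part (c) of Lemma \ref{weight}, applied to each coordinate, gives $\E[\Phi\|h_o'\|^2]\ge0$. Parseval's identity and Lemma \ref{decode} give $\sum_o\E\|h_o'\|^2\le\|Ju\|^2$ and
\[
\sum_o\E\|h_o-h_o'\|^2\le e^{-c_0m}\big(\|Ju\|^2+\|u\|^2\big).
\]
By Cauchy--Schwarz, (\ref{squares}) is at least $-2P^{2M}e^{-c_0m/2}(\|Ju\|^2+\|u\|^2)$.

Write $Q_s=\sum uu^*$. Then $\sum\|u\|^2=\tr Q_s$ and $\sum\|Ju\|^2=\E_x\tr(Q_sB_x)$ are both at most $P^2M$. Using $m=3m_0M/2$ and (\ref{choice}), we obtain
\[
\Xi\ge-4P^2M\,2^{-M}.
\]
For large $M$, this contradicts the upper bound. \qed

\subsection{Proof of Theorem \ref{main}}

Take $\mathcal G$ and $C$ from Theorem \ref{quad}, and take any coloring with $K$ colors as in Section \ref{encoding}. Put $\delta=1/(28KC^2)$. We show that a test with tolerance $\delta$ on the benchmark domain has size
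\begin{equation}\label{bench}
r\ge2^{(1-\eps)N}-1.
\end{equation}

Add to the test the following equations, for all $l$ and all vertices $i$, where $c=c(i)$:
\[
p_{b_{l-1},b_l}=p_{b_{c-1},i}=p_{i,b_{K+c}}=1,\qquad p_{i,b_c}=p_{i,b_{K+c-1}}.
\]
The resulting set $\mathcal T'$ has size $r$ and contains every $p^x$. Take $p\in\mathcal T'$, and let $\nu$ induce a rule within $\delta$ of $p$. Under $\nu$, the benchmarks are out of order with probability at most $2K\delta$. Also
\begin{align*}
\nu(b_c\succ i\succ b_{K+c-1})&=\nu(i\succ b_{K+c-1})-\nu(i\succ b_c)+\nu(b_{K+c-1}\succ i\succ b_c)\\
&\le2\delta+2K\delta.
\end{align*}
Vertex $i$ lies above $b_{c-1}$ or below $b_{K+c}$ with probability at most $2\delta$. So, except with probability $6K\delta$, the benchmarks are in order and $i$ occupies one of its two prescribed positions.

Define random bits $x_i=\mathbf 1\{i\succ b_{c(i)}\}$. Then $p_{i,b_{c(i)}}$ is within $\delta$ of $\E_\nu x_i$. For an edge with $c(i)<c(j)$, (\ref{moments}) shows that $p_{j,i}$ is within $13K\delta$ of $\E_\nu[x_j(1-x_i)]$. Thus $p_{j,b_{c(j)}}-p_{j,i}$ is within $14K\delta$ of $\E_\nu[x_ix_j]$.

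For a $C$-admissible $f$, substitute these expressions for $x_i$ and $x_ix_j$ to get an affine function $\ell_f$ with $\ell_f(p^x)=f(x)$. There are at most $2CN$ nonconstant monomials, so
\[
\ell_f(p)\ge\E_\nu f-28KC^2\delta N\ge-N\quad\text{on }\mathcal T'.
\]
Apply Lemma \ref{factor} to the functions $\ell_f+N$. Theorem \ref{quad} then gives (\ref{bench}).

Now take $K=C+1$, which allows a greedy coloring, and $N=n-2K-1$. The benchmark domain has $O(n)$ menus. A test on a larger domain projects to a test on this one with the same size and tolerance. Rescaling $\eps$ and enlarging $C$ completes the proof. \qed

\subsection{Proof of Proposition \ref{converse}}

Partition $X$ into $K$ parts, each with at least $\lfloor n/K\rfloor$ elements. Require $p$ to be a random choice rule, which takes at most $k|\mathcal X|$ inequalities. For each part, require that $p$ be rationalizable on the menus that avoid it. By Theorem \ref{upper}, this takes at most $n2^{(1-1/K)n}$ inequalities per part. Every rationalizable rule passes.

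If $p$ passes, extend the $K$ rationalizing distributions to $X$ and average them. A menu meets at most $k$ parts, so all but $k$ of the distributions reproduce $p$ on that menu. The average is therefore within $k/K$ of $p$. \qed

\subsection{Proof of Proposition \ref{designs}}

For the first case, fix a set $B$ of $k-2$ alternatives. Given a test $\mathcal T$ with tolerance $\delta$, let $\mathcal T'$ consist of the vectors $p'$ on the pairs in $X\setminus B$ for which some $p\in\mathcal T$ satisfies
\[
p'_{a,b}=p(a,\{a,b\}\cup B),\qquad p'_{a,b}+p'_{b,a}=1
\]
for all pairs. Ranking $B$ last shows that $\mathcal T'$ contains every rationalizable rule. If $\nu$ induces a rule within $\delta$ of $p$, then $\nu(a\succ b)\ge p'_{a,b}-\delta$ and $\nu(b\succ a)\ge p'_{b,a}-\delta$. So $\mathcal T'$ has tolerance $\delta$. Apply Theorem \ref{main} to these $n-o(n)$ alternatives, with $\eps/2$ in place of $\eps$.

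For the second case, assume $\eps<1$, and take $\mathcal G$ and $C$ from Theorem \ref{quad} with $N=\lceil(1-\eps)n\rceil$. Partition the vertices into $C+1$ independent sets. Choose an integer $t\ge1$ with $(C+1)(1-\lambda^4)^t\le\eps/2$, and put $K=2t(C+1)$. Reserve $t$ of the even colors in $\{1,\dots,K\}$ for each independent set. Different even colors use disjoint sets of four benchmarks.

With probability tending to one, the observed menus among the first $\lceil\sqrt n\rceil$ alternatives contain a path $b_0,\dots,b_{2K}$. Call one of the other $n-\lceil\sqrt n\rceil$ alternatives \emph{usable} if, for each independent set, it is compared with all four benchmarks of some color reserved for that set. Alternatives fail to be usable independently, with probability at most $\eps/2$. So there are $N$ usable alternatives with probability tending to one.

The menus among these alternatives are independent of everything examined so far. By \cite{AF}, a random graph on $N$ vertices with fixed positive edge probability contains any given $N$-vertex graph of bounded degree with probability tending to one. Find a copy of $\mathcal G$, and give each vertex a reserved color for which its four comparisons are observed. The domain now contains a benchmark domain, so (\ref{bench}) applies. Rescaling $\eps$ completes the proof. \qed

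\end{document}
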